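\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\title{The volume conjecture for compact hyperbolic polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quantum spin network of the one-skeleton of any compact convex hyperbolic polyhedron, evaluated at $q=e^{2\pi i/r}$ with colors given by the exterior dihedral angles, grows exponentially at the rate of the volume. This settles a conjecture of Kolpakov and Murakami, and the compact case of Belletti's extension to vertices of arbitrary valence. The proof turns the face recursions of Costantino, Gu\'eritaud and van der Veen into a maximum principle. Cauchy's arm lemma then pushes any excess of growth towards degenerate polyhedra, where it is excluded by a spinorial argument. A Harnack inequality gives the matching lower bound.
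\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and basic definitions}

\subsection{The Volume Conjecture}
Kashaev's conjecture \cite{Ka,MM} predicts that the colored Jones polynomials of a hyperbolic knot, at roots of unity, grow at the rate of the volume of its complement. Costantino, Gu\'eritaud and van der Veen \cite{CGV} proposed an analogue for hyperideal polyhedra, in terms of a leading Laurent coefficient of the Kauffman bracket of the one-skeleton. They found one recursion for each face, whose classical limit says that the face closes up. They deduced that the growth rate satisfies the same equations as the volume, \emph{provided} that ratios of neighboring brackets converge.

At the root of unity of Chen and Yang \cite{CY} the bracket itself grows exponentially, and one can ask about ordinary polyhedra. Kolpakov and Murakami \cite{KM} conjectured that the growth rate is the volume for every simple polyhedron. Belletti \cite{Be} extended the conjecture to arbitrary valence and to hyperideal vertices, and showed that it implies Stoker's conjecture \cite{Be2}. It was proved by Chen and Murakami \cite{CM} for tetrahedra with at least one ideal or hyperideal vertex, following Costantino \cite{Co}, and by Belletti and Yang \cite{BY} for a family of prisms and related polyhedra. In those cases the bracket is a product of $6j$-symbols. In general it is an alternating sum in many variables, with exponentially large cancellations.

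We prove the conjecture for all compact convex polyhedra. We never estimate the state sum; we work with the recursions instead.

\subsection{Framework, notation, and results}

\subsubsection{On hyperbolic polyhedra}
Polyhedra are convex. The \emph{skeleton} of a polyhedron $P\subset\HH^3$ is the plane graph $\Ga$ of its vertices and edges, and $P$ is \emph{simple} if $\Ga$ is trivalent. We write $\ga_e=\ga_e(P)\in(0,\pi)$ for the exterior dihedral angle at an edge $e$, and $l_e$ for its length. The Schl\"afli formula reads $d\Vol=\frac12\sum_e l_e\,d\ga_e$.

\subsubsection{Invariants of planar graphs and the main result}
Let $r$ be odd, and put
\[
k=\frac r2,\qquad [n]=\frac{\sin(\pi n/k)}{\sin(\pi/k)} .
\]
A \emph{coloring} of a plane graph is a map $c:E\to\mathbb N$ with even sum at every vertex. Our colors are twice those of \cite{CGV}. A sequence of colorings $c_r$ \emph{converges to} $\ga\in\R^E$ if $\pi c_r/k\to\ga$.

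For trivalent $\Ga$, let $\langle\Ga,c\rangle_{\rm K}$ be the Kauffman bracket of \cite{KL,MV} with loop value $-[2]$. Let $\vartheta_v$ be the bracket of the theta graph carrying the three colors at $v$. Put
\[
B(c)=B(\Ga,c)=\langle\Ga,c\rangle_{\rm K}\Big/\prod_v\sqrt{|\vartheta_v|},
\]
and $B(c)=0$ if $c$ is not admissible. This is the unitary bracket up to a fourth root of unity.

For a general $\Ga$, replace each vertex by a planar trivalent tree, obtaining a graph $\hat\Ga$. The \emph{Yokota invariant} \cite{Be} is, up to sign,
\[
Y_r(\Ga,c)=\sum_{\hat c}\ \prod_{e\ \rm new}(-1)^{\hat c(e)}[\hat c(e)+1]\ B(\hat\Ga,\hat c)^2,
\]
where $\hat c$ runs over the admissible extensions of $c$.

\begin{theorem}\label{main}
Let $P$ be a compact convex hyperbolic polyhedron with skeleton $\Ga$, and let $c_r$ be any sequence of colorings converging to $\ga(P)$. Then
\[
\lim_{r\to\infty}\frac{\pi}{r}\log|Y_r(\Ga,c_r)|=\Vol(P).
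\]
If $P$ is simple, this says that $\frac{2\pi}r\log|B(c_r)|\to\Vol(P)$. In that case, moreover,
\[
B(c_r+\delta)/B(c_r)\longrightarrow\exp\Big(\frac12\sum_e\delta_e\,l_e\Big)
\]
for every $\delta\in\Z^E$ with even sum at each vertex.
\end{theorem}

The last assertion is the analogue of the hypothesis assumed in \cite{CGV}. We obtain two corollaries, the second of them purely geometric.

\begin{corollary}\label{hyper}
The first limit also holds if some trivalent vertices of $P$ are hyperideal, provided that the truncation of $P$ is compact and its truncation planes cut off no other vertex. Here $\Vol(P)$ is the volume of the truncation.
\end{corollary}

\begin{corollary}\label{mono}
If two compact convex hyperbolic polyhedra $P,P'$ have the same skeleton and $\ga_e(P')\le\ga_e(P)$ for all $e$, then $\Vol(P')\le\Vol(P)$.
\end{corollary}

We do not treat ideal vertices, hyperideal vertices of higher valence, or the Laurent coefficient considered in \cite{CGV}.

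\subsubsection{Plan of the paper}
Section \ref{geom} contains the geometric lemmas. They rely on Cauchy's sign-counting method and on the Gauss image of Rivin and Hodgson \cite{RH}. Section \ref{brackets} defines the growth rate and lists some moves that control it. In Section \ref{rec} the recursions of \cite{CGV} yield a maximum principle and a Harnack inequality. Theorem \ref{main} is proved in Section \ref{proof}. The Appendix proves the case of dihedral rigidity that we need.

\section{Geometry of polygons and polyhedra}\label{geom}

The outer normals of the faces at a finite vertex $v$ span a convex spherical polygon, the \emph{Gauss polygon} of $v$. Its sides are the $\ga_e$ for $e\ni v$, and its perimeter $p_v$ is less than $2\pi$. Its angle at the normal of a face $f$ is the exterior angle $\theta_{v,f}$ of $f$ at $v$. At an ideal vertex, $p_v=2\pi$ and $\theta_{v,f}=\pi$.

\begin{theorem}[\cite{Mo,We}]\label{stoker}
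The compact convex hyperbolic polyhedra with a given skeleton form, up to isometry, a smooth manifold on which the dihedral angles are local coordinates.
\end{theorem}

\subsection{Closed polygons}
Put
\[
D(x)=\begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix},\qquad
R(\theta)=\begin{pmatrix}\cos\frac\theta2&-\sin\frac\theta2\\ \sin\frac\theta2&\cos\frac\theta2\end{pmatrix}.
\]
The \emph{face equation} is
\begin{equation}\label{face}
D(x_1)R(\theta_1)\cdots D(x_p)R(\theta_p)=-\Id .
\end{equation}
A solution with $|x_j|=e^{l_j/2}\ge1$ describes a closed polygon in $\HH^3$ with sides $l_j$ and exterior angles $\theta_j$, twisted by $2\arg x_j$ along its $j$-th side. When some sides have length zero, the exterior angle at the resulting corner is at most the sum of the $\theta_j$ involved. A convex planar polygon gives the solution $x_j=e^{l_j/2}$.

\begin{lemma}\label{arm}
Let $\kappa=\pm1$. Let $X$ be a $\mathrm{CAT}(\kappa)$ space and $F$ a convex polygon in the model plane of curvature $\kappa$, of perimeter less than $2\pi$ if $\kappa=1$.
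\begin{enumerate}
\item[(a)] Suppose that a chain in $X$ has the same side lengths as a chain of consecutive sides of $F$, and interior angles at least as large. Then its endpoints are at least as far apart.
\item[(b)] Suppose that a closed polygon in $X$ has the same side lengths as $F$, and interior angles at least as large at all vertices but one. Then all distances between its vertices equal those in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the arm lemma \cite{AKP}. For (b), Reshetnyak's theorem \cite{AKP} majorizes the polygon by a convex model polygon $F'$ with the same sides and with angles at least as large. Cauchy's arm lemma gives $F'\cong F$. So the distances are at most those in $F$. The opposite inequalities follow from (a), applied to chains that do not pass through the exceptional vertex.
\end{proof}

In the next two lemmas, $K$ is a polyhedron of finite volume and $0<t<1$.

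\begin{lemma}\label{vertex}
Let $v$ be a vertex of $K$ of valence $d$. Consider a $d$-gon divided by diagonals into spherical triangles, possibly degenerate, whose sides are the numbers $t\ga_e$ for $e\ni v$, in cyclic order. Call its corner $f$ \emph{tame} if no diagonal of length zero ends there, and the sum $\theta'_f$ of the angles at $f$ satisfies $\theta'_f\le\theta_{v,f}$ and $\theta'_f<\pi$. Then at least two corners are tame.
\end{lemma}

\begin{proof}
The union of the triangles is $\mathrm{CAT}(1)$ by Reshetnyak's gluing theorem. The angle between the two sides at $f$ is $\pi$ if a diagonal of length zero ends at $f$, and is $\min(\pi,\theta'_f)$ otherwise.

If $v$ is ideal, the perimeter is $2\pi t<2\pi$. A majorizing convex polygon has at least two angles less than $\pi$, and these corners are tame.

If $v$ is finite, rescale the union by $1/t$. It remains $\mathrm{CAT}(1)$, and it now has the sides of the Gauss polygon. At a corner that is not tame, its angle is strictly larger than that of the Gauss polygon, so the two neighboring corners are strictly farther apart. By Lemma \ref{arm}(b) this cannot happen at $d-1$ corners.
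\end{proof}

\begin{lemma}\label{open}
Let $F$ be a face of $K$, with sides $l_j\in(0,\infty]$ and exterior angles $\theta_j$. There is no sequence of closed polygons in $\HH^3$ with the following two properties. The sides converge to $l_j/t$. At every corner but one, the exterior angles converge to a limit that is at most $\theta_j$ and less than $\pi$.
\end{lemma}

\begin{proof}
Rescale $\HH^3$ by $t$. We get a space $X$ of curvature $-1/t^2<-1$, in which the sides converge to $l_j$.

Suppose that $F$ is compact, and pass to a limit polygon. At a non-exceptional corner, the two neighboring vertices are strictly farther apart in $X$ than in $F$. This contradicts Lemma \ref{arm}(b).

Otherwise, call the sides with $l_j=\infty$ \emph{long}. Two consecutive long sides meet at a \emph{junction}, which is either an ideal corner or a chain of finite sides. Along a subsequence, they converge near the junction to two rays in $X$. We claim that these rays have distinct endpoints, unless the junction contains the exceptional corner. At an ideal corner this holds because the limit angle is less than $\pi$. For a chain, Lemma \ref{arm}(a) shows that the point at time $T$ on the first ray has distance at least $c\,e^{-T}$ from the second ray, with $c>0$, since this is true in $F$. If the rays were asymptotic in $X$, this distance would be $O(e^{-T/t})$. This proves the claim.

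Cut the polygon open at the junction containing the exceptional corner. We obtain a chain of geodesics whose lengths tend to infinity, with bounded backtracking between consecutive ones. It is a uniform quasi-geodesic, so the distance between its ends tends to infinity. But its ends lie in a single junction, of bounded size.
\end{proof}

\subsection{Rigidity of the face equations}
A \emph{wall polyhedron} is a compact polyhedron with one vertex of valence four and all others trivalent. That vertex can be resolved in two ways by an edge of length zero. The angle of the new edge is the corresponding diagonal of the Gauss polygon.

\begin{lemma}\label{rigid}
Let $P$ be a compact simple polyhedron or a resolved wall polyhedron, with trivalent skeleton $\Ga$.
\begin{enumerate}
\item[(a)] The angles $\ga$ are local coordinates on the space of configurations of planes near $P$, modulo isometry. The signed edge lengths $l(\ga)$ are analytic, and $x=e^{l(\ga)/2}$ solves all face equations. There is an analytic function $V$ with $dV=\frac12\sum l_e\,d\ga_e$ that equals the volume where all $l_e>0$.
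\item[(b)] At $\ga=\ga(P)$, every solution of the face equations with $|x_e|=e^{l_e/2}$ has $x_e=\pm e^{l_e/2}$, with an even number of minus signs around each face. At such a solution, the differential of the equations with respect to $x$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
With the angles fixed, the linearization of \eqref{face} is a real linear relation $\sum\dot l_j\,n_j=0$ among the poles $n_j\in\R^{2,1}$ of the sides of the face. These poles are the vertices of a convex polygon in an affine plane. So a nontrivial relation has at least four sign changes. For the two faces containing an edge of length zero, it has at least two.

Suppose that $\dot l\ne0$, and that $m$ faces contain an edge where it is nonzero. Then there are at least $4m-4$ sign changes in all. Cauchy's combinatorial lemma allows at most $4m-8$ if $m\ge3$, and none if $m=2$. This proves injectivity.

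In particular, an infinitesimal motion of the planes that preserves the angles also preserves the lengths, and is therefore trivial. The number of edges is $3\,\#\{\text{faces}\}-6$, so the angles are local coordinates. The rest of (a) follows from the Schl\"afli formula by analytic continuation.

Finally, a solution as in (b) gives for each face a closed polygon with the same sides as that face and with exterior angles no larger. By Lemma \ref{arm}(b) it is congruent to the face. Hence all twists vanish, including the twist along the edge of length zero, since that twist would strictly decrease an exterior angle.
\end{proof}

\subsection{Short maps}
A \emph{weight} on a plane graph $\Ga$ is a map $w:E\to[0,\infty)$ whose sum at every vertex is less than $2\pi$.

For connected $\Ga$, a \emph{$w$-short map} assigns to each face $f$ a point $y_f\in S^2$, so that $d(y_f,y_g)\le w_e$ whenever $e$ separates $f$ from $g$. Send the dual edges to minimizing arcs. The boundary of each dual cell becomes a loop of length $L<2\pi$, and such a loop lies in a ball of radius $L/4$. Fill it in an open hemisphere. The filling is unique up to homotopy, because the poles of such hemispheres form a convex set. So $y$ has a \emph{degree}.

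The same definition applies to any map of the dual graph to $S^2$ for which these loops are shorter than $2\pi$, and the degree is locally constant among such maps.

\begin{lemma}\label{euclid}
Let $Q\subset\R^3$ be a compact convex Euclidean polyhedron. If $w_e<\ga_e(Q)$ for all $e$, then its skeleton has no $w$-short map of degree $\pm1$.
\end{lemma}

This is proved in the Appendix. In the opposite direction we use the following result.

\begin{theorem}[Burago, Bavard; see \cite{Ba}]\label{bavard}
A smooth metric on the $2$-sphere with curvature at most $1$ has a point where the injectivity radius is at least $\pi$.
\end{theorem}

For trivalent $\Ga$, let $\mathcal D(\Ga)$ be the set of weights satisfying the weak triangle inequalities at each vertex. A point $\ga\in\mathcal D(\Ga)$ gives a spherical triangle, possibly degenerate, for each vertex. These triangles glue to a sphere $S$ whose vertices are the faces of $\Ga$. If $\ga$ is positive, let $\Theta_f$ be the sum of the angles at $f$.

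\begin{lemma}\label{large}
If $\ga\in\mathcal D(\Ga)$ is positive and $\Theta_f\ge2\pi$ for all $f$, then there is a $\ga$-short map of degree $\pm1$.
\end{lemma}

\begin{proof}
It suffices to find, for each small $\eta>0$, a $(1+\eta)$-Lipschitz map $S\to S^2$ of degree $\pm1$. Indeed, shrinking each triangle to a point shows that such a map restricts to a hemisphere filling on it, up to homotopy. We then straighten the edges and let $\eta\to0$.

Multiply $\ga$ by a factor slightly larger than $1$. This increases every angle of a nondegenerate triangle, and leaves the other angles equal to $0$ or $\pi$. We can now make all lengths rational, keeping the same triangles degenerate and keeping $\Theta_f\ge2\pi$. From now on we allow one \emph{exceptional} vertex, where the angle sum is arbitrary.

We remove the degenerate triangles. Choose one, $T$, whose longest side $s$ is as long as possible, and let $T'$ be the triangle across $s$.
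\begin{itemize}
\item If $T'$ is nondegenerate, flipping $s$ replaces $T,T'$ by two nondegenerate triangles with the same union.
\item Otherwise $s$ is also the longest side of $T'$. The two triangles cover the same segment, and the flip replaces $s$ by a strictly shorter diagonal.
\item If that diagonal has length zero, contract it and collapse the two triangles. If its ends are distinct, they merge into a vertex of angle sum $\Theta+\Theta'-2\pi$, which we declare exceptional if one of the ends was. If its ends coincide, $S$ is pinched in two. We keep a side with no exceptional vertex other than the pinch point, and declare the pinch point exceptional. This side contains a triangle, since a vertex of angle sum zero is exceptional.
\end{itemize}
The sides of the degenerate triangles stay in a fixed discrete subgroup of $\R$, so the process ends. At each step, a Lipschitz map of degree $\pm1$ on the new sphere gives one on the old sphere, with the same constant.

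Near a vertex of angle $\alpha$, the metric is now $d\rho^2+\varphi(\rho)^2d\phi^2$ with $\varphi=\frac\alpha{2\pi}\sin\rho$. If $\alpha>2\pi$, replace $\varphi$ by a smoothing of $\max(\varphi,\sin(\rho+\rho_0))$, with $\rho_0$ small. If $\alpha<2\pi$, which happens at most once, replace $\varphi$ by a smoothing of $\max(\varphi,\rho_0)$, and double the surface along the short geodesic $\rho=0$. The curvature is then at most $1$.

By Theorem \ref{bavard} and Rauch's theorem, polar coordinates at a suitable point define a $1$-Lipschitz map to $S^2$, under which a generic point has exactly one preimage. If we doubled, the two halves, capped off, have degrees $\pm1$ and $0$, and we keep the first. Letting $\rho_0\to0$ gives the required map.
\end{proof}

\section{Growth rates of Kauffman brackets}\label{brackets}

Let $n_1,\dots,n_d$ be colors with $\frac\pi k\sum n_i\le2\pi-\eta$, where $\eta>0$ is fixed and $r$ is large. Let $H(n_1,\dots,n_d)$ be the space of Temperley--Lieb diagrams in a disc with these Jones--Wenzl projectors on the boundary.

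The colorings of any planar trivalent tree form an orthogonal basis of this space \cite{KL}. All quantum integers in their norms are of the form $[n]$ with $0<n<k$, so they are positive. Hence $H$ is a Hilbert space, after a global change of sign of the form. Its dimension is bounded by a power of $k$. A tree with normalized trivalent vertices is a unit vector once it is multiplied by $\prod\sqrt{[n+1]}$ over its inner edges. Since $1\le[n+1]\le k$, these factors will never matter. In particular all terms of $Y_r$ have the same sign when the colors at each vertex are this small.

Let $\Ga$ be any plane graph with a weight $w$. Given a coloring $c$ and a unit vector $\xi_v\in H$ at each vertex, we have a bracket $\langle\Ga,c,\xi\rangle$. Put
\[
M(\Ga,w)=\lim_{\eta\to0}\ \limsup_{r\to\infty}\ \frac\pi k\log\max\Big\{|\langle\Ga,c,\xi\rangle|:\ \frac\pi k\,c\le w+\eta\Big\}.
\]
This is monotone and upper semicontinuous in $w$. It is finite, because a bracket is a sum of polynomially many products of boundedly many $6j$-symbols, each at most exponentially large.

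For trivalent $\Ga$ and $\ga\in\mathcal D(\Ga)$, let $\Phi(\ga)=\Phi_\Ga(\ga)$ be the supremum of $\limsup\frac\pi k\log|B(c_r)|$ over all sequences converging to $\ga$. This function is upper semicontinuous. For every choice of trees,
\begin{equation}\label{trees}
M(\Ga,w)=\max\{\Phi_{\hat\Ga}(\ga):\ \ga\in\mathcal D(\hat\Ga),\ \ga_e\le w_e\text{ for all edges $e$ of }\Ga\}.
\end{equation}
More precisely, the maximum of $\Phi_{\hat\Ga}$ over the inner edges of one tree, with all other variables fixed, does not depend on the choice of that tree.

The weight of a circle transverse to $\Ga$ is the total weight of the edges that it crosses.

\begin{lemma}\label{moves}
\begin{enumerate}
\item[(a)] If a circle has weight less than $2\pi$, then $M(\Ga)\le M(\Ga')+M(\Ga'')$, where $\Ga'$ and $\Ga''$ are obtained by collapsing either side of the circle to a vertex.
\item[(b)] Let a small disc around a vertex grow to a disc $\Delta$, so that its boundary always has weight less than $2\pi$. Suppose that the boundary crosses vertices one at a time, and that the edges leading from the crossed vertex into the disc are consecutive. Then $M(\Ga)\le M(\Ga/\Delta)$.
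\item[(c)] $M$ does not decrease when the two edges of a bigon are merged and their weights are added. It does not change when a two-valent vertex is erased and the smaller weight is kept.
\item[(d)] $M$ does not decrease when an edge of weight zero is deleted.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), insert an orthonormal basis of the space $H$ of the circle.

For (b), regard a tangency with an edge as the crossing of a two-valent vertex. Each step glues two vectors along a bundle of consecutive edges, possibly empty. Use tree bases in which this bundle is fused to a single edge. Two basis vectors then glue either to zero or to a basis vector for the new circle, up to a polynomial factor. So the glued vector has polynomially bounded norm.

For (c), fuse the two edges. The fused color is at most the sum of the two colors.

For (d), a bridge must have color zero. Any other edge can be pushed, inside an adjacent face, onto the rest of the boundary of that face. By (b) we may absorb a point of it into each vertex that it passes. Then we apply (c).
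\end{proof}

\section{Recursion relations associated to faces}\label{rec}

Let $\Ga$ be trivalent, and let $f$ be a face bounded by a simple cycle $e_1,\dots,e_p$. Let $\ga\in\mathcal D(\Ga)$ be positive on these edges, and let $\theta_j$ be the angle between the sides $\ga_{e_j}$ and $\ga_{e_{j+1}}$ in the spherical triangle of their common vertex.

Let $L_f$ be the lattice of those $\delta\in\Z^p$ whose entries all have the same parity. A monomial $x^\delta$ acts on functions on $L_f$ as the shift by $\delta$. The following is the limit of the circle recursions of \cite{CGV}. We recall the argument in order to fix signs and to include degenerate triangles.

\begin{lemma}\label{limit}
Suppose that $c_r$ converges to $\ga$, and that $B(c_r+\delta)/B(c_r)\to u(\delta)$ for all $\delta\in L_f$, along a subsequence. Then $u$ is annihilated by the four entries of
\[
D(x_1)R(\theta_1)\cdots D(x_p)R(\theta_p)+\Id .
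\]
\end{lemma}

\begin{proof}
We use two formulas from \cite{MV}. First, fusing a strand of color $1$ with an edge of color $n$ gives the color $n+1$ with coefficient $1$, and the color $n-1$ with coefficient $-[n]/[n+1]$. These tend to the entries of $\sigma=\mathrm{diag}(1,-1)$.

Second, let a strand of color $1$ run across the corner $ab$ of a vertex $(a,b,c)$, changing the colors to $a\pm1$ and $b\pm1$. With $s=(a+b+c)/2$, this is a multiple of the new vertex. The multiples, with rows and columns indexed by the two signs, are
\[
\begin{pmatrix}1&[s-a]/[b]\\ [s-b]/[a]&-[s+1][s-c]/[a][b]\end{pmatrix}.
\]
We have $|\vartheta|=[s+1]!\,[s-a]!\,[s-b]!\,[s-c]!/[a]!\,[b]!\,[c]!$. After normalizing the vertices, the half-angle formulas of spherical trigonometry show that this matrix tends to
\[
C(\theta)=\begin{pmatrix}\cos\frac\theta2&\sin\frac\theta2\\ \sin\frac\theta2&-\cos\frac\theta2\end{pmatrix}=R(\theta)\sigma .
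\]

Fix $\delta_1,\delta_p=\pm1$. Insert a strand of color $1$ across the corner between $e_p$ and $e_1$, and change the colors by $\delta_p$ and $\delta_1$ between the strand and the vertex. Collapsing the small triangle gives $B(c)$ times a coefficient that tends to $C(\theta_p)_{-\delta_1,-\delta_p}$. Alternatively, we can push the strand across $f$ and fuse it with $e_2,\dots,e_{p-1}$. Comparing the two results gives, in the limit,
\[
D(x_1)C(\theta_1)\sigma D(x_2)\cdots C(\theta_{p-1})D(x_p)\,u=\big(C(\theta_p)_{-\delta_1,-\delta_p}\big)u .
\]
Multiply on the right by $\sigma$. The matrix on the right-hand side becomes $-R(\theta_p)^{-1}$, as required.

This argument applies even when $c$ is not admissible at the last corner, since the graph with the inserted strand then vanishes. Suppose that $c$ violates a triangle inequality at another corner. The limit angle there is $0$ or $\pi$. Every shift with a nonzero limit coefficient preserves the violation, so all terms of the limit equation vanish.
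\end{proof}

\begin{proposition}[Maximum principle]\label{max}
Let $g$ be a $C^1$ function, and suppose that $\Phi-g$ has a finite local maximum on $\mathcal D(\Ga)$ at $\ga$. Then the face equation \eqref{face} of $f$ has a solution with $|x_j|=\exp(\partial g/\partial\ga_{e_j})$.
\end{proposition}

\begin{proof}
Adding $|\cdot-\ga|^2$ to $g$, we may assume that the maximum is strict. Let $c_r$ maximize $|B(c)|\exp(-\frac k\pi g(\frac\pi kc))$ over a small neighborhood. Along a subsequence, $c_r$ converges to $\ga$ and $B(c_r+\delta)/B(c_r)\to u(\delta)$. Here $u(0)=1$, and $u(\delta)e^{-\delta\cdot\nabla g}$ is bounded.

Suppose that the four Laurent polynomials of Lemma \ref{limit} have no common zero with the stated moduli. By Wiener's lemma, $1$ is a combination of them whose coefficients are absolutely convergent Laurent series on that torus. Then $u=0$, a contradiction.
\end{proof}

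\begin{proposition}\label{short}
Let $\Ga$ be connected, with all valences at least three. If $M(\Ga,w)>0$, then there is a $w$-short map of degree $\pm1$.
\end{proposition}

\begin{proof}
By \eqref{trees}, we may assume that $\Ga$ is trivalent and that $\Phi(w)>0$. Indeed, a short map for $\hat\Ga$ is a short map for $\Ga$ of the same degree. We use induction on the number of vertices.

Fix a small $\eta>0$, and maximize
\[
\Phi(\ga)-\eta\sum_e\ga_e-A\sum_e\max(\ga_e-w_e,0)^2
\]
over $\ga\in\mathcal D(\Ga)$ with $\ga\le w+\eta$. For $A$ large, a maximizer $\ga$ satisfies $\ga<w+\eta$ and $\Phi(\ga)>0$. It suffices to find a $\ga$-short map of degree $\pm1$, since we can then let $\eta\to0$.

Suppose that some $\ga_e$ vanishes. We may take $e$ not to be a loop, since a loop is attached to a bridge and $\ga$ vanishes on bridges. Delete $e$ and erase the two-valent vertices. By Lemma \ref{moves}, some component has $M>0$, and this component is not a circle. By induction it has a short map of degree $\pm1$. Every face of $\Ga$ lies in a face of this component, so we get the required map for $\Ga$.

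Otherwise $\Ga$ has no bridge, so all its faces are bounded by simple cycles. All partial derivatives of the subtracted function are positive. By Proposition \ref{max}, each face $f$ gives a closed polygon in $\HH^3$ with positive sides and total curvature $\Theta_f$. Fenchel's inequality, which holds in $\HH^3$, gives $\Theta_f\ge2\pi$. Now apply Lemma \ref{large}.
\end{proof}

\begin{proposition}[Harnack inequality]\label{harnack}
Let $P,\Ga,V$ be as in Lemma \ref{rigid}, and put $\ga^\circ=\ga(P)$. Suppose that $\Phi(\ga)\le V(\ga)+O(|\ga-\ga^\circ|^2)$ near $\ga^\circ$. Then there is a ball $U$ around $\ga^\circ$ with the following property. If
\[
\frac\pi k\log|B(c_r)|\longrightarrow V(\ga)
\]
for one sequence $c_r$ converging to one point $\ga\in U$, then this holds for all sequences converging to any point $\ga\in U$. Moreover $B(c_r+\delta)/B(c_r)\to e^{\delta\cdot l(\ga)/2}$ for all of them.
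\end{proposition}

\begin{proof}
Let $L\subset\Z^E$ be the lattice of vectors with even sum at each vertex. It is generated by the vectors that equal $\pm1$ on the edges of one face and $0$ elsewhere. Let $|\delta|$ be the corresponding word norm.

Replace $x_e$ by $e^{l_e(\ga)/2}x_e$ in the face equations. They become equations on the complex torus of characters of $L$, solved by the trivial character. By Lemma \ref{rigid}(b), for $\ga=\ga^\circ$ this is the only unitary solution, and it is nondegenerate. So for $\ga$ near $\ga^\circ$, it is the only solution in a fixed tubular neighborhood of the unitary characters, and it is still nondegenerate. By Cartan's Theorem B, each $x^\delta-1$ is a combination of the equations with coefficients holomorphic on that neighborhood. The Laurent coefficients of such functions decay exponentially. Hence there is $\eps>0$ such that
\begin{equation}\label{liouville}
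\text{every solution $u$ of these equations with $|u(\delta)|\le e^{\eps|\delta|}$ is constant.}
\end{equation}

Put $b(c)=|B(c)|\exp(-\frac k\pi V(\frac\pi kc))$. Choose $\rho\ll\eps$, and let $U$ have radius $\rho'\ll\rho$. Let $c'_r$ be any colorings with $\frac\pi kc'_r\in U$. Let $c^*_r$ maximize $b(c)\,e^{-\eps|c-c'_r|}$ over the colorings with $\frac\pi kc$ in the ball of radius $\rho$ around $\ga^\circ$.

At the given sequence, $\frac\pi k\log$ of this quantity is at least $-C_1\eps\rho'-o(1)$. Outside the ball of radius $\rho/2$ it is at most $C_2\rho^2-C_3\eps\rho+o(1)$, with $C_3>0$. So $\frac\pi kc^*_r$ lies in the ball of radius $\rho/2$.

Every limit of the functions $e^{-\delta\cdot l/2}B(c^*_r+\delta)/B(c^*_r)$ is bounded by $e^{\eps|\delta|}$. It equals $1$ by Lemma \ref{limit} and \eqref{liouville}. If $c^*_r\neq c'_r$ for arbitrarily large $r$, then one step towards $c'_r$ would increase the maximized quantity. Thus $c^*_r=c'_r$ for large $r$.

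Since $c'_r$ was arbitrary, the ratios converge as claimed, uniformly on $U$. Any two colorings in $U$ are joined by $O(k)$ steps, so their values of $b$ differ by a factor $e^{o(k)}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{The upper bound}

\begin{theorem}\label{upper}
If $P$ is a compact convex polyhedron with skeleton $\Ga$ and $0<t<1$, then $M(\Ga,t\ga(P))\le\Vol(P)$.
\end{theorem}

By Theorem \ref{stoker}, for $t$ near $1$ the vector $\ga(P)/t$ is the angle vector of a polyhedron near $P$. So Theorem \ref{upper} implies
\begin{equation}\label{upper1}
M(\Ga,\ga(P))\le\Vol(P).
\end{equation}

We prove Theorem \ref{upper} by induction on the number of edges. The induction hypothesis extends to a polyhedron $K$ of finite volume with fewer edges than $\Ga$. To see this, shrink $K$ slightly by a homothety of the Klein model, and increase $t$ slightly.

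\begin{proposition}\label{degen}
Let $P_n$ be compact polyhedra with skeleton $\Ga$, such that $M(\Ga,t\ga(P_n))-\Vol(P_n)$ is bounded below by a positive constant. Then, up to isometries, a subsequence converges to a polyhedron of finite volume with skeleton $\Ga$.
\end{proposition}

\begin{proof}
We pass to subsequences freely. Let $\ga(P_n)\to\ga$, and give $\Ga$ the weight $t\ga$. Suppose that the conclusion fails. By upper semicontinuity, we get a contradiction if we prove that
\begin{equation}\label{goal}
M(\Ga,t\ga)\le\liminf\Vol(P_n).
\end{equation}

For a sequence of base points $o=(o_n)$ with $o_n\in P_n$, place $o_n$ at the center of the Klein model. Then $P_n$ converges to a convex polytope $K$ of dimension at most three, with finite or ideal vertices. If $\dim K=3$, then $K$ has no more vertices and no more faces than $P_n$. By Euler's formula, it has fewer edges unless its skeleton is $\Ga$, which we have excluded.

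We record two observations. First, let $e$ be an edge with $\ga_e>0$, and let $x$ be a limit point of $e$ that is not a vertex of $K$. The two faces at $e$ converge to supporting half-spaces of $K$ with distinct normals. It follows that the line of $e$ converges to the line of an edge of $K$ through $x$.

Second, cut $P_n$ by a plane transverse to an edge of $K$ at an interior point. The normals of the section turn monotonically. So the angles $\ga_e$ of the edges crossed near that point add up to the exterior angle of $K$ along its edge. This angle is to be read as $\pi$ if $\dim K=2$, and as $2\pi$ if $\dim K=1$. In particular, a plane cutting off a small cap at a vertex of $K$ defines a circle of weight at most $2\pi t$.

\emph{Step 1: cutting along long necks.} Start with $o_n$ a vertex of $P_n$. For an ideal vertex $\zeta$ of $K$, let $\mathcal V_\zeta$ be the set of vertices of $\Ga$ converging to $\zeta$. Choose a new base point on a segment from $o_n$ to a point of $\mathcal V_\zeta$. Its distance from $o_n$ is the least Gromov product $(a|a')_{o_n}$ with $a,a'\in\mathcal V_\zeta$, where $a=a'$ is allowed.

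Seen from the new base point, the vertices outside $\mathcal V_\zeta$ are exactly the vertices converging to one ideal point. The vertices in $\mathcal V_\zeta$ do not all converge to one ideal point. So we can repeat the construction inside $\mathcal V_\zeta$, and it terminates. We obtain finitely many base points whose mutual distances tend to infinity. Their limits $K_o$ satisfy $\sum_o\Vol(K_o)\le\liminf\Vol(P_n)$.

Each set $\mathcal V_\zeta$ is cut off by a circle of weight at most $2\pi t$. By Lemma \ref{moves}(a), $M(\Ga)\le\sum_oM(\Ga_o)$, where $\Ga_o$ is obtained by collapsing the caps at the ideal vertices of $K_o$. It remains to show that $M(\Ga_o)\le\Vol(K)$ for each $K=K_o$.

If $K$ is a point, then $\Ga_o=\Ga$, and the Euclidean angles of $P_n$ in the Klein model also tend to $\ga$. For large $n$ they all exceed $t\ga$. So $M(\Ga_o)\le0$, by Proposition \ref{short} and Lemma \ref{euclid}. From now on, $\dim K\ge1$.

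\emph{Step 2: caps at finite vertices.} Let $v$ be a finite vertex of $K$, placed at the center of the Klein model, and let $C$ be its tangent cone. Choose a unit vector $a\in C$ that has positive inner product with every nonzero vector of $C$. For instance, normalize the point nearest to $0$ in the convex hull of the unit generators of $C$.

A generic plane orthogonal to $a$ and close to $v$ cuts a cap $Q_n$ off $P_n$. Regard $Q_n$ as a Euclidean polyhedron. Its old faces converge to supporting planes through $v$. So its old dihedral angles tend to the $\ga_e$. Since $a\in C$, the exterior angles along its new face are at least $\pi/2-o(1)$.

Let $\Ga_v$ be obtained from $\Ga$ by collapsing the outside of the cap to a vertex. Suppose that $M(\Ga_v)>0$. Then $\Ga_v$ has a $t\ga$-short map of degree $\pm1$. The loop around the collapsed vertex has length at most $2\pi t$, so it lies in a ball of radius $\pi t/2$. Assign the center of that ball to the new face of $Q_n$. The degree is unchanged, and for large $n$ this contradicts Lemma \ref{euclid}.

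Hence $M(\Ga_v)\le0$. By Lemma \ref{moves}(a), we may collapse all these caps in $\Ga_o$ without decreasing $M$.

\emph{Step 3: edges.} Delete all edges of weight zero, by Lemma \ref{moves}(d). By the first observation, what remains outside the caps runs along the edges of $K$. For each edge of $K$, let the disc around one of its ends grow along it, following a family of transverse planes, until it reaches the cap at the other end. By the second observation, the boundary of the disc always has weight at most $2\pi t$. By convexity, Lemma \ref{moves}(b) applies.

We are left with one vertex for each vertex of $K$, and a bundle of parallel edges for each edge of $K$. If $\dim K=1$, the bracket is the pairing of two unit vectors, so $M\le0$. Otherwise, merge each bundle by Lemma \ref{moves}(c). If $\dim K=2$ we obtain a cycle, and again $M\le0$. If $\dim K=3$ we obtain the skeleton of $K$ with the weight $t\ga(K)$, and $M\le\Vol(K)$ by induction. This proves \eqref{goal}.
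\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Suppose that the inequality fails for some polyhedron with skeleton $\Ga$. For small $\eps>0$, consider
\[
J_\eps(P)=M(\Ga,t\ga(P))-\Vol(P)-\eps\sum_v\frac1{2\pi-p_v(P)}
\]
on the set of all compact polyhedra with skeleton $\Ga$. Its supremum is bounded below by a positive constant. By Proposition \ref{degen}, a maximizing sequence converges to a polyhedron with skeleton $\Ga$. That polyhedron is compact, because of the last term. So $J_\eps$ has a maximizer $P_\eps$. By Proposition \ref{degen} again, along a sequence $\eps\to0$ the $P_\eps$ converge to a polyhedron $K$ of finite volume with skeleton $\Ga$.

Choose trees at the vertices, and let $\ga^\eps\in\mathcal D(\hat\Ga)$ realize $M(\Ga,t\ga(P_\eps))$ in \eqref{trees}. Then $\ga^\eps_e=t\ga_e(P_\eps)$ on every edge of $\Ga$. Otherwise we could decrease $\ga_e(P_\eps)$ alone, by Theorem \ref{stoker}, and this would increase $J_\eps$.

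Regard the two subtracted terms of $J_\eps$ as a function $g$ of $t\ga(P)$, independent of the inner edges of the trees. By Theorem \ref{stoker}, $\Phi_{\hat\Ga}-g$ has a local maximum at $\ga^\eps$. For an edge $e$ of $\Ga$,
\[
2\frac{\partial g}{\partial\ga_e}=\frac1t\Big(l_e(P_\eps)+2\eps\sum_{v\in e}(2\pi-p_v)^{-2}\Big)\longrightarrow\frac{l_e(K)}t\in(0,\infty].
\]

We may assume that $\ga^\eps$ converges. Its limit defines, at each vertex of $K$, a triangulated polygon as in Lemma \ref{vertex}. A vertex of valence $d_v$ has at most $d_v-2$ corners that are not tame. By Euler's formula,
\[
\sum_v(d_v-2)=2\,\#\{\text{faces}\}-4 .
\]
So some face $f$ has at most one corner that is not tame.

If there is such a corner, change the tree at that vertex so that the two edges of $f$ meet at a trivalent vertex. As noted after \eqref{trees}, we can choose the new inner values so that $\Phi$ is unchanged. We still have a local maximum of $\Phi-g$. For small $\eps$, all edges of $f$ in $\hat\Ga$ now have positive angle.

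Proposition \ref{max} gives closed polygons in $\HH^3$. The inner edges of the trees contribute sides of length zero, and the other sides converge to $l_e(K)/t$. At a tame corner, every limit of the exterior angle is at most $\theta'_f$. This contradicts Lemma \ref{open}.
\end{proof}

\subsection{The lower bound}
Call a compact simple polyhedron \emph{good} if Theorem \ref{main} holds for it. By \eqref{upper1}, the hypothesis of Proposition \ref{harnack} holds at every compact simple polyhedron. So a polyhedron is good as soon as one sequence of colorings has the right growth rate, and goodness is locally constant among simple polyhedra.

\emph{Step 1: crossing a wall.} Let $P$ be a wall polyhedron with skeleton $\Ga^\circ$, and let $\Ga,\Ga'$ be its two resolutions. For angle vectors $\beta$ on $\Ga^\circ$ near $\ga(P)$, let $V^\circ(\beta)$ be the volume of the corresponding polyhedron with skeleton $\Ga^\circ$. By \eqref{upper1},
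\begin{equation}\label{wall}
\Phi_\Ga(\ga)\le V^\circ(\ga|_{\Ga^\circ}),\qquad\Phi_{\Ga'}(\ga')\le V^\circ(\ga'|_{\Ga^\circ}).
\end{equation}
The functions $V^\circ$ and $V$ have the same value and gradient at $P$, since the new edge has length zero. So Proposition \ref{harnack} applies at $P$, for both $\Ga$ and $\Ga'$.

Suppose that some good polyhedra with skeleton $\Ga$ converge to $P$. Then a sequence of colorings of $\Ga$ converging to the angles of the resolved polyhedron $P$ has growth rate $\Vol(P)$. Change the tree at the four-valent vertex. We get colorings of $\Ga'$, with the same colors on $\Ga^\circ$, whose growth rate is at least $\Vol(P)$. By \eqref{wall} it equals $\Vol(P)$.

Let $\ga'$ be a limit point of these colorings. By \eqref{wall}, $\Phi_{\Ga'}-V^\circ$ has a local maximum at $\ga'$. Apply Proposition \ref{max} to a face that touches the new edge of $\Ga'$ but does not contain it. We obtain a closed polygon with the same sides as the corresponding face of $P$, and with the same angles except possibly at one corner. By Lemma \ref{arm}(b), that angle agrees as well. It determines the value of $\ga'$ on the new edge, which is therefore the diagonal of the Gauss polygon.

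So the colorings converge to the angles of the second resolution. By Proposition \ref{harnack}, the polyhedra with skeleton $\Ga'$ near $P$ are good.

\emph{Step 2: connectedness.} Any two compact simple polyhedra with the same number $m\ge5$ of faces are joined by a path of simple polyhedra and finitely many wall polyhedra, all with $m$ faces.

Indeed, in the Klein model their polars are sets of $m$ points in convex position. Choose a strictly convex body with these points on its boundary, and interpolate between its gauge function and that of a ball. This moves the points to a sphere while keeping them in convex position. On the sphere we can move them freely.

After a generic perturbation of the path, at most one quadruple of points is coplanar at any time, and this happens only finitely often. Keep the centroid at the origin, take polars again, and apply homotheties so that the whole path lies in the Klein ball.

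\emph{Step 3: a good polyhedron with $m\ge5$ faces.} Put $\beta=3\pi/10$. By Andreev's theorem \cite{RHD}, there are truncated tetrahedra $T_1,T_2$ with the following interior dihedral angles.
\begin{itemize}
\item $T_1$ has one hyperideal vertex. The three edges there have angle $\beta$, and the other three have angle $2\pi/5$.
\item $T_2$ has two hyperideal vertices. The five edges that meet them have angle $\beta$, and the remaining edge has angle $\pi/2$.
\end{itemize}
All truncation triangles are congruent and equilateral. Glue a chain $T_1,T_2,\dots,T_2,T_1$ along them, with $m-5$ copies of $T_2$. The result is a compact simple convex polyhedron with $m$ faces. Its skeleton is a vertex sum of tetrahedra, so its unitary bracket is the product of their $6j$-symbols \cite{Be}.

We use the theorem of Chen and Murakami \cite[Theorem 2]{CM}: \emph{if admissible colorings converge to the exterior angles of a hyperbolic tetrahedron with at least one ideal or hyperideal vertex, then $\frac{2\pi}r\log|6j|$ tends to the volume of its truncation.} It shows that our polyhedron is good.

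By Steps 1--3, every compact simple polyhedron with at least five faces is good.

\emph{Step 4: tetrahedra.} Let $P$ be a compact tetrahedron, and let $c_r$ converge to $\ga(P)$. Cut off a tiny neighborhood of a vertex by a plane nearly parallel to one of the faces there. We obtain a prism $P'$. Extend $c_r$ to colorings $c'_r$ converging to $\ga(P')$.

One edge of the new triangle has angle close to zero. So the triangle can be collapsed through circles of weight less than $2\pi$, by contracting the other two edges. As in Lemma \ref{moves}(b), $|B(c'_r)|\le k^C|B(c_r)|$ for some constant $C$. Hence the growth rate of $B(c_r)$ is at least $\Vol(P')$, which is arbitrarily close to $\Vol(P)$. With \eqref{upper1}, this shows that $P$ is good.

\emph{Step 5: arbitrary valence.} Let $P$ be any compact convex polyhedron, with skeleton $\Ga$. The upper bound for $Y_r$ follows from \eqref{upper1}.

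Let $X$ be the space of configurations of planes near those of $P$, modulo isometry. Let $X_0\subset X$ consist of the polyhedra with skeleton $\Ga$. By Theorem \ref{stoker}, the angles on the edges of $\Ga$ define a submersion on $X$, whose fiber through $P$ is transverse to $X_0$. The non-simple configurations lie in finitely many smooth hypersurfaces containing $X_0$. By transversality, none of these hypersurfaces contains the fiber. So there are simple polyhedra $P'$ arbitrarily close to $P$ with the same angles on the edges of $\Ga$.

The skeleton of $P'$ is a graph $\hat\Ga$. Extend $c_r$ to colorings $\hat c_r$ converging to $\ga(P')$. All terms of $Y_r$ have the same sign, so $|Y_r(\Ga,c_r)|\ge B(\hat\Ga,\hat c_r)^2$. Since $P'$ is good,
\[
\liminf\frac\pi r\log|Y_r(\Ga,c_r)|\ge\Vol(P').
\]
Letting $P'\to P$ completes the proof of Theorem \ref{main}.\qed

\subsection{Proofs of the corollaries}
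For Corollary \ref{hyper}, push each truncation plane slightly outwards. This gives a compact convex polyhedron $P^+$. It is the union of the truncation of $P$ with truncated tetrahedra, each having one hyperideal vertex. Extend the colorings to $P^+$. The Yokota invariant of $P^+$ is that of $P$ times the squares of the $6j$-symbols of these tetrahedra \cite{Be}. Now apply Theorem \ref{main} to $P^+$, and \cite{CM} to the tetrahedra.

For Corollary \ref{mono}, Theorem \ref{main}, the monotonicity of $M$ and \eqref{upper1} give
\[
\Vol(P')\le M(\Ga,\ga(P'))\le M(\Ga,\ga(P))\le\Vol(P).\qed
\]

\appendix
\section{Proof of Lemma \ref{euclid}}

The lemma is a form of Gromov's dihedral rigidity; see \cite{WXY} for much more general statements. We follow the smoothing method of Brendle \cite{Br}, with a logarithmic cutoff at the vertices.

We use the following result from \cite[\S2]{Br}. Let $\Omega\subset\R^3$ be a smooth compact convex domain, with outer normal $\nu$ and mean curvature $H$, the sum of the principal curvatures. Let $N:\partial\Omega\to S^2$ be smooth and homotopic to $\nu$. Then there is a nonzero $2\times2$ matrix-valued function $s$ on $\Omega$ such that
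\begin{equation}\label{spinor}
\mathsf c(\nu)\,s=s\,\mathsf c'(N)\ \text{ on }\partial\Omega,\qquad
\int_\Omega|\nabla s|^2\le\frac12\int_{\partial\Omega}(\|dN\|_{\rm tr}-H)\,|s|^2 .
\end{equation}
Here $\mathsf c$ and $\mathsf c'$ are fixed Clifford multiplications of $\R^3$ on $\mathbb C^2$, and $\|\cdot\|_{\rm tr}$ is the trace norm.

Suppose that $y$ is a $w$-short map of degree $\pm1$. After a reflection, its degree is $1$. Let $\Omega_\eps$ be the $\eps^2$-neighborhood of $Q$. Its boundary consists of flat faces, cylinders around the edges, and spherical caps at the vertices.

On the face $f$, put $Y=y_f$. Across a cylinder, let $Y$ run at constant speed along the arc from $y_f$ to $y_g$. Since $w_e<\ga_e(Q)$, we have $\|dY\|_{\rm tr}\le H$ on the faces and the cylinders.

The loop of $Y$ around a vertex $v$ lies in an open hemisphere. Let $\kappa^v_\tau$, for $0\le\tau\le1$, be the homothety of that hemisphere towards its pole with ratio $1-\tau$. It is $1$-Lipschitz. For $x\in\partial\Omega_\eps$, let $\rho(x)$ be the distance from $v$ to the point of $Q$ nearest to $x$. Put $N=Y$ away from the vertices, and near $v$ put
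\[
N=\kappa^v_\tau(Y),\qquad
\tau=\begin{cases}0&\text{if }\rho\ge\eps,\\ \log(\eps/\rho)/\log(1/\eps)&\text{if }\eps^2\le\rho\le\eps,\\ 1&\text{if }\rho\le\eps^2.\end{cases}
\]
Then $N$ is constant on the spherical caps, and it has degree $1$. The positive part of $\|dN\|_{\rm tr}-H$ is supported where $\eps^2\le\rho\le\eps$, and there it is at most $C/(\rho\,|\log\eps|)$. So the square of its $L^2$ norm is $O(1/|\log\eps|)$. This remains true after a sufficiently small smoothing of the $C^{1,1}$ domain $\Omega_\eps$ and of the Lipschitz map $N$.

The domains $\Omega_\eps$ are convex and lie between two fixed balls. So the trace inequality $\|s\|_{L^4(\partial\Omega_\eps)}\le C\|s\|_{H^1(\Omega_\eps)}$ holds with a uniform constant. By \eqref{spinor}, the corresponding functions $s_\eps$ satisfy
\[
\|\nabla s_\eps\|^2_{L^2}\le o(1)\,\|s_\eps\|^2_{H^1}.
\]
After normalization, a subsequence converges in $H^1$ to a constant matrix $s\ne0$.

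Let $n_f$ be the normal of the face $f$. The boundary condition passes to the limit on each face, so $\mathsf c(n_f)s=s\,\mathsf c'(y_f)$. For adjacent faces $f$ and $g$ this gives
\[
\mathsf c(n_f-n_g)\,s=s\,\mathsf c'(y_f-y_g).
\]
Clifford multiplication by a vector multiplies norms by the length of that vector. Hence $|n_f-n_g|=|y_f-y_g|$. This contradicts $d(y_f,y_g)\le w_e<\ga_e(Q)$.\qed

\end{document}
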